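\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Dd}{\mathcal{D}}
\newcommand{\Jj}{\mathcal{J}}
\newcommand{\Pp}{\mathcal{P}}
\newcommand{\Yy}{\mathcal{Y}}
\newcommand{\eps}{\varepsilon}
\newcommand{\MWIS}{\textsc{MWIS}}

\title{A polynomial-time algorithm for the Maximum Weight Independent Set Problem in graphs excluding subdivided claws and a long tadpole}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The \textsc{Maximum Weight Independent Set} problem asks for a heaviest set of pairwise nonadjacent vertices in a weighted graph. Chudnovsky, Pilipczuk, Pilipczuk, and Thomass\'e gave quasi-polynomial time approximation schemes for it in two families of graph classes: graphs excluding a fixed forest of paths and subdivided claws, and graphs without long holes.

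We solve the problem exactly, in polynomial time, in a family of classes that contains both and goes beyond their union. Let $H$ be a graph of maximum degree at most three with at most one cycle and at most one vertex of degree three in each component. We prove that the problem is polynomial-time solvable in graphs with no induced subdivision of $H$. In particular, it is polynomial-time solvable in graphs without large apples. All these classes also have the clique--stable set separation property.
\end{abstract}

\section{Introduction}

A set of vertices of a graph is \emph{independent} if it spans no edge. In \textsc{Maximum Weight Independent Set} (\MWIS) the input is a graph $G$ with weights $\mathbf w\colon V(G)\to\mathbb N$, and the goal is an independent set of largest total weight.

The problem is NP-hard in planar graphs of maximum degree three~\cite{GJ}, and stays so when every edge is replaced by a long path of odd length~\cite{Poljak}. Alekseev~\cite{Alekseev} observed that it is therefore NP-hard in $H$-free graphs, those with no induced copy of $H$, unless every component of $H$ is a path or a subdivided claw. Let $\mathcal S$ be the family of such forests. For $H\in\mathcal S$, being $H$-free is the same as having no induced subdivision of $H$. This suggests a wider question: for which $H$ is \MWIS{} tractable in graphs with no induced subdivision of $H$? The instances above show that $H$ must be planar and subcubic, and a construction of Bonnet and Chang~\cite{BC1} shows that this is not enough.

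Chudnovsky, Pilipczuk, Pilipczuk, and Thomass\'e~\cite{CPPT} gave a quasi-polynomial time approximation scheme and a subexponential-time algorithm when $H\in\mathcal S$ and when $H$ is a cycle. Exact quasi-polynomial algorithms followed for paths~\cite{GL}, cycles~\cite{GLPPR}, and all of $\mathcal S$~\cite{GLMPPR}. The published polynomial-time algorithms cover special cases, such as $P_6$-free graphs~\cite{GKPP}, fork-free graphs~\cite{LM}, and graphs with no hole of length at least five~\cite{ACPRS}.

\paragraph{Our results.}
We allow $H$ to contain subdivided claws and a cycle at the same time, and the cycle may carry a pendant path.

\begin{theorem}\label{thm:main}
Let $H$ be a graph of maximum degree at most three that has at most one cycle and at most one vertex of degree three in each component. Then \MWIS{} can be solved in polynomial time in graphs with no induced subdivision of $H$.
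\end{theorem}

Theorem~\ref{thm:main} includes every $H\in\mathcal S$ and every cycle. It also applies to classes that contain all forests and all cycles, so that neither a forest nor long holes are excluded. One example is the class of graphs in which no long hole is anticomplete to a long subdivided claw. Another comes from \emph{apples}, which are holes with one pendant vertex. Apple-free graphs were handled in~\cite{BLM}, and Lozin, Milani\v c, and Purcell~\cite{LMP} studied the case where only large apples are forbidden.

\begin{corollary}
For every $t$, \MWIS{} can be solved in polynomial time in graphs with no induced apple on at least $t$ vertices.
\end{corollary}

The proof also gives the clique--stable set separation property~\cite{BLT}, which fails in general graphs~\cite{Goos}.

\begin{theorem}\label{thm:cs}
Let $H$ be as in Theorem~\ref{thm:main}. Every graph with no induced subdivision of $H$ has a family of polynomially many vertex sets such that, for every clique $K$ and every independent set $I$ disjoint from $K$, some member contains $K$ and avoids $I$.
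\end{theorem}

The degrees of the polynomials depend on $H$. They come from a compactness argument and we give no bound on them. Our proof does not cover graphs $H$ with two cycles, or with two vertices of degree three in one component.

Let us describe the method. The algorithm is a dynamic program over all vertex sets that a polynomial-time procedure can describe from constantly many vertices. Let $I$ be the optimum solution. Call two vertices \emph{far} if they are nonadjacent and have no common neighbor in $I$. The first ingredient says that a set without many pairwise far vertices, a clique for instance, is contained in a describable set that has few vertices of $I$. Such a set can be guessed and deleted.

Guessing at every level of a recursion would give only quasi-polynomial time, so old guesses must be forgotten. This is the second ingredient. We measure progress by a region whose boundary is controlled by a bounded set of terminals. The region need not be describable, but the unsolved subproblem inside it is. When there are too many terminals, a balanced extended strip decomposition lets us replace many of them by few.

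\paragraph{Related work.}
Bonnet and Chang~\cite{BC2} recently gave a quasi-polynomial time approximation scheme for every class excluding an induced minor. Chudnovsky and Rz\k a\.zewski~\cite{CR}, building on Hajebi and Spirkl~\cite{HS}, gave a polynomial-time algorithm for $H\in\mathcal S$ when an induced biclique is excluded as well. Our Lemma~\ref{lem:transversal} is an analog of a packing lemma of~\cite{HS}, and Lemma~\ref{lem:cut} and Claim~\ref{cl:select} have counterparts in~\cite{CR}. Lemma~\ref{lem:balanced} adapts the proof of Bourneuf, Masa\v r\'ikov\'a, Nadara, and Pilipczuk~\cite{BMNP}. Guessing supersets of separators, and making the optimum unique, follows the container method of~\cite{ACPRS}. The critical prefixes of Section~\ref{sec:dense} go back to the enumeration of maximal independent sets in graphs without large induced matchings~\cite{Farber,Alekseev2}. Growing a set until it first covers a block is from~\cite{LPSS}.

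\paragraph{Organization.}
Section~\ref{sec:prelim} collects tools about finite graphs, and Section~\ref{sec:alg} gives the algorithm. Section~\ref{sec:dense} proves the first ingredient and Theorem~\ref{thm:cs}. Section~\ref{sec:far} shows how to separate far vertices, and Section~\ref{sec:main} proves Theorem~\ref{thm:main}.

\section{Preliminaries}\label{sec:prelim}

We write $N[X]$ and $N(X)=N[X]\setminus X$ for closed and open neighborhoods. A set $Z$ \emph{dominates} $X$ if $X\subseteq N[Z]$. Two sets are \emph{anticomplete} if they are disjoint and no edge joins them. We identify induced subgraphs with their vertex sets.

Fix $s,t\ge1$ and put $\ell=2t+2$. A \emph{spider} is an induced subdivided claw with three legs of $t$ edges each. A \emph{tadpole} is an induced subgraph formed by a hole on at least $\ell$ vertices and a path on $t$ vertices, its \emph{tail}, with a single edge between the hole and an end of the tail. Every tadpole contains a spider. An \emph{obstruction} consists of $s$ spiders and a tadpole, pairwise anticomplete. Let $\Cc$ be the class of graphs with no obstruction.

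For $H$ as in Theorem~\ref{thm:main} and $s,t$ large, every obstruction contains an induced subdivision of $H$. So it suffices to treat $\Cc$. Every subdivision of an obstruction contains an obstruction. Hence there is $h$ such that
\begin{equation}\label{eq:biclique}
\text{no graph in $\Cc$ has an induced subdivision of $K_{h,h}$ in which every edge is subdivided.}
\end{equation}
All constants may depend on $s$ and $t$.

\subsection{Extended strip decompositions}

An \emph{extended strip decomposition} of $G$, or just a \emph{decomposition}, consists of
\begin{itemize}
\item a graph $M$, whose vertices we call \emph{nodes};
\item a partition of $V(G)$ into possibly empty \emph{parts} $\eta(o)$, one for each node, edge, and triangle $o$ of $M$;
\item an \emph{interface} $\eta(e,u)\subseteq\eta(e)$ for each end $u$ of each edge $e$ of $M$.
\end{itemize}
Distinct interfaces at a node $u$ are complete to each other, and the edges between them are the \emph{cross edges} at $u$. Every other edge between different parts either joins $\eta(u)$ to an interface at $u$, or joins $\eta(\Delta)$ to $\eta(e,u)\cap\eta(e,v)$ for an edge $e=uv$ of a triangle $\Delta$.

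The \emph{atoms} are the node parts, the triangle parts, and, for each edge $e=uv$, the sets
\[
\eta(e)\setminus(\eta(e,u)\cup\eta(e,v)),\qquad
(\eta(u)\cup\eta(e))\setminus\eta(e,v),\qquad
(\eta(v)\cup\eta(e))\setminus\eta(e,u),
\]
and $A_e=\eta(u)\cup\eta(v)\cup\eta(e)\cup\bigcup_{\Delta\supseteq e}\eta(\Delta)$. The \emph{full atoms} are the sets $A_e$ and the parts of isolated nodes. Every atom lies in a full atom. A decomposition restricts to induced subgraphs, and the partition into components is the \emph{trivial} decomposition.

A decomposition is \emph{rigid} if all interfaces and all parts of isolated nodes are nonempty. Then $N(A)$ is dominated by at most two vertices for every full atom $A$: for $A=A_e$, take one vertex in each interface of $e$. A vertex $z$ is \emph{peripheral} if $\{z\}$ is the interface at a node of degree one.

\begin{theorem}[\cite{CS}, see also~\cite{BMNP}]\label{thm:three}
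Given a graph and three of its vertices, one can find in polynomial time either an induced tree containing them or a rigid decomposition in which they are peripheral.
\end{theorem}

\begin{theorem}[{\cite[Sections 3 and 6.1]{CPPT}}]\label{thm:atoms}
Fix a decomposition of $G$.
\begin{enumerate}
\item[(a)] Every independent set $I$ is covered by a family $\mathcal A_I$ of pairwise anticomplete atoms, and these families have the following property. Given weights and an independent set $J_A$ in each atom $A$, one can compute in polynomial time an independent set of weight at least $\sum_{A\in\mathcal A_I}\mathbf w(J_A)$ for every $I$.
\item[(b)] If three pairwise anticomplete induced paths each have a peripheral end, then there is no atom $A$ such that $N[A]$ meets all three.
\end{enumerate}
\end{theorem}

A set $X$ \emph{cuts} a node if at most one interface at that node has a vertex outside $X$. This holds if $X$ meets all cross edges at the node, or contains the closed neighborhood of one of them. We say that $X$ \emph{isolates} $A_{uv}$ if it cuts $u$, $v$, and both ends of every edge that has an interface at $u$ or $v$ not contained in $X$. Every set isolates the part of an isolated node. A full atom can thus be isolated by cutting at most four nodes, one after another.

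\begin{lemma}\label{lem:cut}
If $X$ isolates a full atom $A$, then every component $C$ of $G-X$ that meets $N[A]$ lies in a full atom.
\end{lemma}
\begin{proof}
We may assume that $A=A_{uv}$ and that $C$ meets an edge part, as otherwise $C$ lies in a single part. Then $C$ meets $\eta(uv)$ or an interface at $u$ or $v$. So it meets $\eta(f)$ for an edge $f$ whose ends are both cut. Consider a path from $\eta(f)$ to another edge part, with no inner vertex in an edge part. Its ends lie in two distinct interfaces at an end of $f$. Hence $C$ contains no such path, and $C\subseteq A_f$.
\end{proof}

\begin{lemma}\label{lem:balanced}
There are a constant $b$ and a polynomial-time algorithm that, given $G\in\Cc$ and $T\subseteq V(G)$, finds a set $Q$ of at most $b$ vertices, an induced subgraph $G'$ containing $G-N[Q]$, and a rigid decomposition of $G'$ in which no atom contains more than half of $T$.
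\end{lemma}
\begin{proof}
Call a set \emph{big} if it contains more than half of $T$. Greedily choose up to $s$ pairwise anticomplete spiders, put their vertices into $Q$, and delete their closed neighborhoods. What remains has no tadpole, and we call it $G$ from now on. We may assume that it has a big component.

Grow a Gy\'arf\'as path $P=v_0\dots v_k$ as follows. Start in the big component. While $G-N[v_0,\dots,v_i]$ has a big component, choose $v_{i+1}$ adjacent to that component and to $v_i$, but not to earlier vertices. At the end $G-N[P]$ has no big component. If $k\le t+\ell+3$, add $P$ to $Q$ and use the trivial decomposition. Otherwise, let $C$ be the big component of $G-N[v_0,\dots,v_{k-1}]$. It contains a neighbor of $v_k$.

Put $Q_0=\{v_0,\dots,v_{t-1}\}\cup\{v_{k-\ell-2},\dots,v_{k-1}\}$. Obtain $G'$ by deleting $v_{k-2}$ and $N[Q_0]\setminus P$. The vertices $v_0,v_{k-3},v_{k-1}$ have degree one in $G'$. An induced tree of $G'$ containing them would, together with $v_{k-2}$, contain a tadpole. So Theorem~\ref{thm:three} gives a rigid decomposition of $G'$ in which they are peripheral. If no atom is big, add $Q_0$ to $Q$ and return it.

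Let $A$ be a big full atom. It meets $C$, so some induced path from $v_{k-1}$ inside $\{v_{k-1},v_k\}\cup C$ reaches $A$. This path is anticomplete to $P_1=v_0\dots v_{k-3}$. By Theorem~\ref{thm:atoms}(b), applied with an initial and a final segment of $P_1$, at most two vertices of $P_1$ lie in $N_{G'}[A]$. Add to $Q$ these vertices, $Q_0$, $v_k$, and at most two vertices dominating $N_{G'}(A)$. A big component of $G-N[Q]$ would meet $A$, hence lie in $A$, hence be anticomplete to $P$. This is impossible, so the trivial decomposition of $G-N[Q]$ works.
\end{proof}

\subsection{Anticomplete sets and domination}

A \emph{cost} on a graph is a nonnegative, monotone, subadditive function $\kappa$ on vertex sets with $\kappa(\emptyset)=0$.

\begin{theorem}[\cite{CSSS}]\label{thm:mass}
For every graph $J$ there is $\delta>0$ with the following property. If $G$ has no induced subdivision of $J$, and $\kappa$ is a cost with $\kappa(V(G))=1$ and $\kappa(N[v])<\delta$ for all $v$, then $G$ has two anticomplete sets of cost at least $\delta$.
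\end{theorem}

Applying this repeatedly, each time inside one of the two sets obtained, gives the following.

\begin{corollary}\label{cor:mass}
For all $k,r$ there is $n_0$ such that, if $G\in\Cc$ has a cost with $\kappa(V(G))\ge n_0$ and $\kappa(N[v])\le1$ for all $v$, then $G$ has $k$ pairwise anticomplete sets of cost more than $r$.
\end{corollary}

\begin{lemma}\label{lem:heavy}
For every $\eps>0$ there are $k,r$ with the following property. Let $\pi$ be a probability distribution on an independent set $T$ of $G\in\Cc$. Let $K_1,\dots,K_k$ be pairwise anticomplete sets all of whose vertices $x$ satisfy $\pi(N(x))\ge\eps$. Then some $K_j$ is dominated by at most $r$ vertices of $T$.
\end{lemma}
\begin{proof}
Suppose not, and sample $z_1,\dots,z_r$ independently from $\pi$. For each pair $\{p,q\}$ and each $j$, choose a vertex of $K_j$ nonadjacent to all $z_i$ with $i\ne p,q$, depending only on these $z_i$. With probability at least $\eps^2$ it is adjacent to both $z_p$ and $z_q$. So for some sample, an $\eps^2/2$ fraction of the pairs each succeed for at least $\eps^2k/2$ indices $j$. For $r$ large, these pairs contain a $K_{h,h}$, by the K\H ov\'ari--S\'os--Tur\'an theorem. For $k$ large we can use distinct indices $j$ for its edges, contradicting~\eqref{eq:biclique}.
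\end{proof}

\begin{corollary}\label{cor:net}
For every $\eps>0$ there is $c$ such that, for $G\in\Cc$ and a nonempty independent set $T$, the vertices with at least $\eps|T|$ neighbors in $T$ are dominated by at most $c$ vertices.
\end{corollary}
\begin{proof}
On the subgraph induced by these vertices, let $\kappa(X)$ be the least number of vertices of $G$ dominating $X$. Combine Corollary~\ref{cor:mass} with Lemma~\ref{lem:heavy} for the uniform distribution.
\end{proof}

Now fix an independent set $I$. Two vertices are \emph{near} if they are equal, adjacent, or have a common neighbor in $I$. Otherwise they are \emph{far}. Two sets are far if every vertex of one is far from every vertex of the other. A set is \emph{$a$-dense} if it has no $a+1$ pairwise far vertices.

\begin{lemma}\label{lem:packing}
For every $a$ there are $k,r$ such that, in a graph of $\Cc$ with $I\neq\emptyset$, among any $k$ pairwise anticomplete subsets of an $a$-dense set, one is dominated by at most $r$ vertices of $I$.
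\end{lemma}
\begin{proof}
Suppose not. At most $a$ of the sets meet $I$, and we discard those. Let $n_1$ be large in terms of $a$ and $h$, and put $\eps=n_1^{-3}$. Form $n_1$ groups of sets, each as large as Lemma~\ref{lem:heavy} requires. By that lemma and the minimax theorem, the union of the $i$th group carries a distribution $\mu_i$ with $\mu_i(N(z))<\eps$ for all $z\in I$.

Sample $x_i$ from $\mu_i$ independently. For each pair $x_i,x_j$ that has a common neighbor in $I$, fix one, depending only on the pair. With positive probability none of these neighbors is adjacent to a third sampled vertex. The $x_i$ are pairwise nonadjacent and no $a+1$ of them are pairwise far. By Ramsey's theorem, some $2h$ of them pairwise have common neighbors in $I$. This contradicts~\eqref{eq:biclique}.
\end{proof}

\section{The algorithm}\label{sec:alg}

\subsection{The table}

Number the vertices of $G$ by $1,\dots,n$, and fix an enumeration of deterministic Turing machines. Let $\Dd_k$ consist of all vertex sets, and all decompositions of induced subgraphs, that one of the first $k$ machines outputs within $(n+1)^k$ steps on input $G$ and a list of at most $k$ vertices. For fixed $k$ this family can be listed in polynomial time. We only consider $k$ large enough that $V(G)\in\Dd_k$.

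Replace the weight of vertex $i$ by $2^{n+1}\mathbf w(i)+2^i$. All weights are now positive, distinct sets have distinct weights, and the unique optimum $I$ is optimal for the original weights.

The algorithm with parameter $k$ stores an independent set $J(C)\subseteq C$ for each vertex set $C\in\Dd_k$. Initially $J(C)=C$ if $C$ is independent, and $J(C)=\emptyset$ otherwise. In one \emph{round} it considers every $C$ and every decomposition in $\Dd_k$ of an induced subgraph of $G[C]$. It gives each atom $A$ the heaviest of the sets $J(C')\cap A$ with $C'\in\Dd_k$, applies Theorem~\ref{thm:atoms}(a), and replaces $J(C)$ if the result is heavier. After $|\Dd_k|+1$ rounds it returns $J(V(G))$. For fixed $k$ this takes polynomial time.

An \emph{island} is a set $C$ with $N(C)\cap I=\emptyset$. Then $I\cap C$ is the unique optimum of $G[C]$. An island $C\in\Dd_k$ is \emph{correct} if $J(C)=I\cap C$, and a correct island stays correct. Fix a round in which no new island becomes correct. An island is \emph{solved} if it is contained in an island that is correct at the start of this round. If $V(G)$ is solved, the algorithm returns $I$.

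\begin{lemma}\label{lem:rule}
Let $C\in\Dd_k$ be an unsolved island and let $I\cap C\subseteq C'\subseteq C$. Then every decomposition of $G[C']$ in $\Dd_k$ has an atom that is an unsolved island.
\end{lemma}
\begin{proof}
The atoms of $\mathcal A_{I\cap C}$ are pairwise anticomplete and cover $I\cap C$, so they are islands. If all are solved, each receives its intersection with $I$. Then $C$ becomes correct in the fixed round, a contradiction.
\end{proof}

\subsection{Passing to a limit}

Suppose that Theorem~\ref{thm:main} is false. Then for every large $k$ the algorithm with parameter $k$ fails on some weighted graph $G_k\in\Cc$. From now on, $(G,I)$ is the ultraproduct of these instances over a nonprincipal ultrafilter.

Thus an \emph{internal} object is a sequence of objects, one in each $G_k$, and an internal statement holds if it holds for almost all $k$. All chosen sets, families, and paths are internal. ``Finite'' means bounded along the sequence. Theorems about finite graphs apply to internal objects, and internal minima exist. We use countable \emph{saturation}: if every finite subset of a countable set of internal conditions is satisfiable, then the whole set is. In particular, if every member of an internal family satisfies an internal bound with some finite constant, then one constant works for all members.

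An object is \emph{definable}, of \emph{level} $j$, if it lies in $\Dd_j$ for a finite $j$. Applying a polynomial-time operation to finitely many definable objects and vertices gives a definable object, of level bounded in terms of the operation and the input levels. Examples are Boolean combinations, neighborhoods, components, atoms, and \emph{prefixes}, that is, initial segments in the vertex order. The set $I$ is not assumed to be definable.

A \emph{zone} is a definable set $X$ such that $X\cap I$ is finite and $N(X\cap I)\subseteq X$. A set is \emph{negligible} if it lies in a zone. It is \emph{$k$-negligible} if the zone has level $k$ and at most $k$ vertices in $I$. Finite unions of negligible sets are negligible. So is every definable set with finitely many vertices in $I$, and so is $N[z]$ for $z\in I$. The common neighborhood of two far vertices is a zone.

A \emph{bad island} is a connected, definable, unsolved island. Apply Lemma~\ref{lem:rule} to trivial decompositions, noting that single vertices of $I$ are solved. This shows that a bad island exists and gives the first two facts below. The third is immediate.
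\begin{enumerate}
\item[(B1)] If $D$ is a bad island and $X$ is a zone, then some component of $D-X$ is a bad island.
\item[(B2)] For every definable decomposition of a bad island, some atom contains a bad island.
\item[(B3)] A connected definable island that contains a bad island is bad.
\end{enumerate}
We shall derive a contradiction.

\section{Dense sets are negligible}\label{sec:dense}

A set is \emph{dense} if it is $a$-dense for some finite $a$. This section uses only that $G$ is an ultraproduct of graphs in $\Cc$ and that $I$ is independent.

\begin{theorem}\label{thm:dense}
Every dense set is negligible.
\end{theorem}

Call a dense set \emph{hard} if it is not negligible. We prove by induction on $j$ that every definable set containing a hard set contains $j$ spiders and a tadpole, pairwise anticomplete. The case $j=s$ gives the theorem.

\subsection{Blocks}

A \emph{block} is a definable set $B$ with internal families $\Jj_1\subseteq\Jj_2\subseteq\cdots$ of subsets of $B$, each closed under taking subsets. Their union must be closed under finite unions, contain all negligible subsets of $B$, and not contain $B$. Members of the union are \emph{small}, and other subsets are \emph{large}. A large definable subset is again a block, and it contains infinitely many vertices of $I$. For example, a hard set $K\subseteq B$ makes $B$ a block, in which $X$ is small if $X\cap K$ is negligible.

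Consider an internal chain of subsets of a block that starts at $\emptyset$, has small increments, and has large union. For every $k$, its first member outside $\Jj_k$ is small. By saturation, some member is large and has large complement in the union. We call this the \emph{prefix principle}. In particular, a block splits into any finite number of blocks.

A vertex $x$ is \emph{light} to $B$ if $B\cap N(x)$ is small, and \emph{full} to $B$ if $B\setminus N(x)$ is small. Vertices of $I$ are light. Two full vertices have a common neighbor in $I$. By saturation, the vertices full to $B$ lie in an internal $1$-dense set disjoint from $I$.

A \emph{blockade} is a finite sequence of disjoint blocks. A \emph{contraction} replaces each block by a large definable subset. Suppose that a property of tuples of blocks is preserved by contraction. To \emph{stabilize} it is to contract so that as many tuples as possible have it. A tuple that then lacks the property lacks it in every further contraction.

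A vertex of a block is \emph{modest} if it is full to no other block of the blockade. A vertex that is modest after a contraction was modest before it.

\begin{lemma}\label{lem:modest}
For every $m$, every sufficiently long blockade has a contraction and $m$ blocks such that each modest vertex in one of these blocks is light to the other $m-1$. Here modesty refers to the whole contracted blockade.
\end{lemma}
\begin{proof}
Call $(p,q)$ \emph{good} if every modest vertex of $B_p$ is light to $B_q$, and stabilize this property. By Ramsey's theorem it suffices to rule out a long sequence of blocks in which no forward pair is good.

In such a sequence we can always make the following \emph{move} from $B_p$ to a later block $B_q$. Pick a modest $x\in B_p$ that is not light to $B_q$. Contract $B_q$ to the neighbors of $x$, and the other blocks after $B_p$ to its non-neighbors. We can also pick a vertex of $I$ and contract all later blocks to its non-neighbors. These steps build any induced forest, from the leaves to the roots.

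They also build a tadpole. Move from the first block to the second with a vertex $x$. Move from the second block to the third with $y$, and from the second to the fourth with $y'$. Extend these two branches to long paths, whose last moves go to the same block, and continue from that block with the tail. If $y$ and $y'$ are adjacent, omit $x$. So $G$ contains an obstruction, a contradiction.
\end{proof}

Given blocks as in Lemma~\ref{lem:modest}, a \emph{light set} is a definable subset of one of them whose vertices are light to all the others. This always refers to the blocks as they were when the lemma was applied.

We build \emph{legs} as follows. There is a \emph{source} block and some \emph{free} blocks. Suppose that a light set in the source has a large neighborhood in a free block. For each $k$, its shortest prefix whose neighborhood leaves $\Jj_k$ in some free block has a small neighborhood in every free block. By saturation, some prefix $W$ has a large neighborhood in one free block and a large non-neighborhood in all of them. We call $W$ a \emph{layer}. Contract the former block to $N(W)$; it stops being free and becomes the next source. Contract the other free blocks to the complement of $N(W)$. After $\ell$ such steps, the last source is the \emph{end block} of the leg. A further leg starts from a free block.

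\begin{lemma}\label{lem:legs}
Let legs with end blocks $U_1,\dots,U_r$ be built in this order, and let $c$ lie in a block that is still free. Let $Y_i\subseteq U_i\cap N(c)$ be large and definable. Then there are pairwise anticomplete induced paths $P_1,\dots,P_r$ such that $P_i$ consists of a vertex $z_i\in I\cap Y_i$ followed by one vertex from each layer of the $i$th leg, and $z_i$ is the only neighbor of $c$ on $P_i$.
\end{lemma}
\begin{proof}
Choose the paths in the order $P_r,\dots,P_1$. The vertices already chosen are light to $U_i$, so some $z_i\in I\cap Y_i$ is adjacent to none of them. Follow neighbors from $z_i$ back through the layers. All required non-adjacencies involving the layers hold by construction.
\end{proof}

The next lemma produces a half-graph pattern, at the price of changing the hard set.

\begin{lemma}\label{lem:threshold}
Let $B_1,\dots,B_m$ be a blockade and let $K^*$ be disjoint from $I$. Let $\Yy$ be an internal family of definable sets of bounded level, each with small complement in every block. Suppose that every definable $F\subseteq\bigcup_jB_j\setminus K^*$ is disjoint from some member of $\Yy$. Then there are $Y_0,\dots,Y_m\in\Yy$ and definable sets $B_j'\subseteq B_j$ such that $K^*\cap B_j'$ is not negligible, $B_j'\subseteq Y_i$ for $i<j$, and $B_j'\cap Y_i=\emptyset$ for $i\ge j$.
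\end{lemma}
\begin{proof}
Fix $k$ and any $Y_0\in\Yy$. Given $Y_0,\dots,Y_{j-1}$, the set $U=B_j\cap Y_0\cap\dots\cap Y_{j-1}$ is large. The set $K^*\cap U$ is not negligible. Otherwise, deleting a zone from $U$ leaves a large definable set disjoint from $K^*$, and this set meets every member of $\Yy$.

Let $W_j$ be the shortest prefix of $U$ for which $K^*\cap W_j$ is not $k$-negligible. Then $K^*\cap W_j$ lies in a zone $X$. So $I\cap W_j$ lies in the definable set $F_j=(W_j\setminus X)\cup(I\cap W_j\cap X)$, which avoids $K^*$. Choose $Y_j$ disjoint from $F_1\cup\dots\cup F_j$.

By saturation we obtain sets $Y_i$ and prefixes $W_j$ such that no $K^*\cap W_j$ is negligible and $Y_i\cap W_j\cap I=\emptyset$ for $i\ge j$. These sets $Y_i\cap W_j$ are zones, so we may take $B_j'=W_j\setminus\bigcup_{i\ge j}Y_i$.
\end{proof}

\subsection{Systems}

Fix a definable set $D$ containing a hard set. An \emph{$a$-system} of length $m$ consists of
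\begin{itemize}
\item disjoint definable sets $B_1,\dots,B_m\subseteq D$;
\item hard sets $K_p\subseteq B_p$ whose union is $a$-dense;
\item connected \emph{roots} $O_p\subseteq D$ such that $B_p\subseteq N(O_p)$ and $O_p$ is anticomplete to $B_q$ for $q>p$.
\end{itemize}
We regard $B_p$ as a block through $K_p$. A contraction also restricts $K_p$.

\begin{lemma}\label{lem:exist}
For some $a$ there are $a$-systems of every length.
\end{lemma}
\begin{proof}
Let $K\subseteq D$ be hard. A definable connected set $O\subseteq D$ \emph{splits} $A\subseteq K$ if both $A\cap N(O)$ and $A\setminus N[O]$ are hard. Suppose that every hard subset of $K$ can be split. Starting with $D_1=D$, let $O_p$ split $K\cap D_p$, and put $B_p=D_p\cap N(O_p)$ and $D_{p+1}=D_p\setminus N[O_p]$. This gives the required systems.

So let $A\subseteq K$ be hard and impossible to split. Its hard subsets cannot be split either. By Lemma~\ref{lem:packing} we may assume that $A$ has no two anticomplete hard subsets. Make $D$ a block through $A$. Every vertex of $D$ is light or full, so by saturation the set $\Omega$ of full vertices is internal. It is $1$-dense and disjoint from $I$.

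Let $L\subseteq D\setminus\Omega$ be definable. \emph{For every component $C$ of $L$, the set $N[C]\cap D$ is small.} Otherwise, order $C$ so that its initial segments are connected. The prefix principle gives an initial segment $O$ such that $A\cap N[O]$ and $A\setminus N[O]$ are hard. By the choice of $A$, the set $A\cap O$ is negligible, so $O$ splits $A$. \emph{Moreover, $L$ is small}, as otherwise the prefix principle, applied to unions of components, gives two anticomplete hard subsets of $A$.

We claim that \emph{for every definable $F\subseteq D\setminus\Omega$, some two vertices of $\Omega$ have no common neighbor in $F$.} Suppose not. Form a graph on $D\setminus F$ by adding an edge between any two vertices with neighbors in a common component of $F$. Then $\Omega$ is a clique of this graph. Compute a minimal chordal completion of it in polynomial time~\cite{RTL}. It has at most $|D|$ maximal cliques, so one that contains $\Omega$, say $\Omega^*$, is definable.

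By~\cite{BT}, any two nonadjacent vertices of a maximal clique of a minimal chordal completion have neighbors in a common component of the rest of the graph. Hence any two vertices of $I\cap\Omega^*$ have neighbors in a common component of $G[D\setminus\Omega^*]$. Assign to each $z\in I\cap\Omega^*$ the set of components adjacent to it. These sets pairwise intersect. By~\eqref{eq:biclique}, there are no $2h$ of them in which every two share an element that lies in none of the others. By the theorem of Ding, Seymour, and Winkler~\cite{DSW}, such a family has a transversal of bounded size. So finitely many sets $N(C)$ cover all but at most one vertex of $I\cap\Omega^*$. Each of them is small in $D$, so $\Omega^*$ is small. As $D\setminus\Omega^*$ is small too, the claim follows.

Split $D$ into many blocks and apply Lemma~\ref{lem:threshold} with $K^*=\Omega$ and $\Yy=\{N(x)\cap N(x'):x,x'\in\Omega\}$. Write $Y_i=N(x_i)\cap N(x_i')$. Shrink each $B_j'$, keeping its intersection with $\Omega$ hard, so that it is complete or anticomplete to each $x_i$ and each $x_i'$. For $j<i$, one of $x_i,x_i'$ is anticomplete to $B_j'$. By Ramsey's theorem we may assume that it is always $x_i$. Take every second $B_j'$, in reverse order, with root $\{x_{j-1}\}$.
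\end{proof}

\begin{lemma}\label{lem:regular}
For all $a,m$, every sufficiently long $a$-system has, after the sets $K_p$ are shrunk, a subsystem of length $m$ of one of two types:
\begin{enumerate}
\item[(F)] for all $p\ne q$, every vertex of $K_p$ is full to $B_q$;
\item[(L)] in the given or the reverse order, for all $p<q$, every vertex of $K_q$ is full to $B_p$ and every vertex of $K_p$ is light to $B_q$.
\end{enumerate}
\end{lemma}
\begin{proof}
Call $(p,q)$ \emph{light} or \emph{full} if all vertices of $K_p$ are light, or all are full, to $B_q$. Shrink the $K_p$ to hard subsets so as to maximize the number of such pairs. By Ramsey's theorem it suffices to rule out two kinds of long sequence.

First suppose that no forward pair is light or full. Take hard sets $K_p'\subseteq K_p$ and $K_q'\subseteq K_q$ with $p<q$. For each $k$, the vertices $x\in K_p'$ for which $K_q'\cap N(x)$ or $K_q'\setminus N(x)$ is $k$-negligible form a negligible set, by maximality. By saturation, some $x\in K_p'$ has hard neighborhood and hard non-neighborhood in each of finitely many given sets $K_q'$. Choosing vertices in turn, we embed any fixed graph, a contradiction.

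Next suppose that all ordered pairs among $n$ sets are light. By saturation there is $k$ such that all the sets $N[x]\cap K_q$ with $x\in K_p$, $p\ne q$, and all $N[z]$ with $z\in I$, are $k$-negligible. Let $\kappa_0(X)$ be the least number of $k$-negligible sets covering $X$, and put
\[
\kappa(X)=\tfrac12\sum_p\min\bigl(1,\kappa_0(X\cap K_p)/n\bigr).
\]
On $\bigcup_pK_p$ this is a cost with total $n/2$, and closed neighborhoods cost at most $1$. A set dominated by $r$ vertices of $I$ costs at most $r/2$. For large $n$, Corollary~\ref{cor:mass} contradicts Lemma~\ref{lem:packing}.
\end{proof}

\subsection{Finding a tadpole}

In a system of type (F) or (L), call $(p,q)$ \emph{blocked} if the vertices of $K_q$ are full to $B_p$ and every definable set of modest vertices of $B_p$ has a small neighborhood in $B_q$. This property is preserved by contraction.

\begin{lemma}\label{lem:terminal}
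There is a constant $m_1$ with the following property. If a system of type (F) or (L) has length $m_1$ and no contraction of it has a blocked pair, then $D$ contains a tadpole.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:modest} and keep the blocks it gives, in the order of (L) if that is the type. In every further contraction, $B_p$ contains a light set with a large neighborhood in $B_q$. This holds for all $p\ne q$ in type (F), and for all $p<q$ in type (L).

Suppose first that we have a connected set $O\subseteq D$ with $B_1\subseteq N(O)$ that is anticomplete to the other blocks. Suppose also that we can build two legs, the first starting in $B_1$, and keep a free block $B_q$ with $K_q$ full to $B_1$ and to both end blocks. Take $c\in K_q$ and paths $P_1,P_2$ from Lemma~\ref{lem:legs}. Let $w\in B_1$ be the last vertex of $P_1$. Choose $z\in I\cap B_1\cap N(c)$, different from $w$ and with no neighbor in $(P_1\cup P_2)\setminus\{w\}$. Join $w$ to $z$ by an edge if there is one, and otherwise by a shortest path through $O$. Together with $c$ and $P_1$ this is a long hole, and $P_2$ provides the tail.

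In type (F), this applies with the root of the first block as $O$. So assume type (L). Put $r=2\ell$ and $g=3r$. Call a tuple $p<j_1<\dots<j_g<q$ \emph{stuck} if no light set in $B_p$ has a large neighborhood in $B_q$ and a large non-neighborhood in every $B_{j_i}$. Stabilize this property. By Ramsey's theorem, we may assume that all tuples are stuck or none is.

Suppose that all are stuck. Take $x\in K_2$, contract $B_1$ to $N(x)$ and the blocks after $B_2$ to the non-neighbors of $x$, and discard $B_2$. Put $O=\{x\}$. Build two legs, keeping free only the blocks after the current source. Each step advances by at most $g$ blocks, so the last block stays free. The first paragraph of this argument applies again.

Suppose that none is stuck, and let $B_q$ be the last block, with $q>6r$. For $i=1,\dots,r$ do the following.
\begin{enumerate}
\item Choose $x_i\in K_{3i}$. Contract $B_{3i-4}$ (if $i>1$), $B_{3i-2}$, and $B_{3i-1}$ to its neighbors, and all blocks after $B_{3i}$ to its non-neighbors.
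\item If $i>1$, choose $y_{i-1}\in I\cap B_{3i-4}$, and contract all later blocks to its non-neighbors.
\item If $i\in\{\ell,r\}$, choose a light set $W_i\subseteq B_{3i-2}$ that allows us to contract $B_q$ to $N(W_i)$ and the $g$ blocks after $B_{3i-2}$ to the complement of $N(W_i)$. Make these contractions.
\end{enumerate}
Then $x_1y_1x_2\dots x_r$ is an induced path. Any $c\in B_q$ has neighbors $w\in W_\ell$ and $w'\in W_r$. The cycle $c\,w\,x_\ell\,y_\ell\dots x_r\,w'$ is a long hole, and the start of the path provides the tail.
\end{proof}

\begin{lemma}\label{lem:tadpole}
The set $D$ contains a tadpole.
\end{lemma}
\begin{proof}
Suppose not. We describe a \emph{round}, which turns a sufficiently long $a$-system into an $m_1$-system of any prescribed length $m$.

Apply Lemma~\ref{lem:regular}. Stabilize the property that a given pair of positions in an $m_1$-tuple of blocks is blocked, with modesty taken within the tuple. By Lemma~\ref{lem:terminal}, every tuple has a blocked pair. By Ramsey's theorem we may assume that it is always at the same positions. Fix all entries of a tuple except the first member of this pair, and let that entry range over a set $J$ of $m$ indices. The second member $B_q$ is the \emph{source} of the round, and all of $J$ lies on one side of $q$.

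Let $K^*$ be an $m_1$-dense set, disjoint from $I$, that contains every vertex full to one of the fixed blocks. Every definable $F\subseteq\bigcup_{j\in J}B_j\setminus K^*$ has a small neighborhood in $B_q$. So some $u\in K_q$ has no neighbor in $F$. Apply Lemma~\ref{lem:threshold} with $\Yy=\{N(u):u\in K_q\}$, listing $J$ in either direction. The sets $B_j'$, with the hard sets $K^*\cap B_j'$ and the old roots, form the new system.

The direction lets us choose between two kinds of round. In an \emph{initial} round, for every set of new blocks closest to $q$, some vertex of the source is complete to these and anticomplete to the other new blocks. In a \emph{final} round, the same holds for every set of new blocks farthest from $q$.

Put $r=t+\ell+2$ and perform $2r$ rounds, starting from a long enough system given by Lemma~\ref{lem:exist}. Make a round final if it is the $(t+2)$nd round with its source on that side, and initial otherwise. Some $r$ rounds have their sources on the same side; take the first $r$ of them. Let $x_{r+1}$ be a vertex in a block of the last system. We can choose $x_i$ in the source of the $i$th of these rounds so that its neighbors among $x_{i+1},\dots,x_{r+1}$ are exactly
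\[
x_{t+2},x_{t+3}\ \text{ if } i=t+1,\qquad x_{r+1}\ \text{ if } i=t+2,\qquad x_{i+1}\ \text{ otherwise.}
\]
These vertices form a tadpole with tail $x_t,\dots,x_1$.
\end{proof}

\subsection{Adding spiders}

\begin{proof}[Proof of Theorem~\ref{thm:dense}]
Lemma~\ref{lem:tadpole} is the case $j=0$ of the induction. Suppose that the statement holds for $j$, but fails for $j+1$ in a definable set $D$ containing a hard $a$-dense set.

Make $D$ a block by letting $\Jj_k$ consist of the subsets all of whose $a$-dense subsets are $k$-negligible. By saturation, a set is large exactly when it contains a hard $a$-dense set. Therefore:
\begin{equation}\label{eq:spiders}
\begin{gathered}
\text{every large definable set contains a spider, and}\\
\text{$D\setminus N[Q]$ is small for every spider $Q\subseteq D$.}
\end{gathered}
\end{equation}
Split $D$ into many blocks and apply Lemma~\ref{lem:modest}. The vertices that are not modest lie in finitely many $1$-dense sets, and each of these meets every small set in a negligible set. Hence \emph{for every small definable subset $W$ of a retained block, $I\cap W$ lies in a light set.}

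Let $U,U'$ be large definable subsets of different retained blocks. We claim that some light set in $U$ has a large neighborhood in $U'$. Suppose not. For each $k$, take a small prefix $W\notin\Jj_k$ of $U$ and a light set $F\subseteq U$ containing $I\cap W$. Then $U'\setminus N(F)$ contains a spider. By saturation, there are a large prefix $W$ and a spider $Q\subseteq U'$ anticomplete to $I\cap W$. But then $W\cap N[Q]$ is a zone and $W\setminus N[Q]$ is small, a contradiction.

So we can build $r=6t+3$ legs, with end blocks $U_1,\dots,U_r$, and keep a free block $R$. Let $L$ be the union of all layers. For a given $k$, take small prefixes $W_i\notin\Jj_k$ of the $U_i$, and light sets $F_i$ containing $I\cap W_i$. Let $C$ be the definable set of vertices of $R$ that are the center of a spider whose other vertices lie in $L\cup\bigcup_iF_i$. If $C$ contained a vertex of $I$, all vertices of that spider would be light to $R$, contrary to~\eqref{eq:spiders}. So $C$ is negligible, and $R\setminus C$ contains a spider.

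By saturation, there are large prefixes $W_i$ and a spider $Q\subseteq R$ such that no vertex of $Q$ is the center of a spider with its other vertices in $L\cup\bigcup_i(I\cap W_i)$. By~\eqref{eq:spiders}, for each $i$ some vertex of $Q$ has a large neighborhood in $W_i$. As $r>2|Q|$, one vertex of $Q$ does so for three indices. Lemma~\ref{lem:legs} makes it the center of such a spider, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cs}]
If no family $\Dd_k$ works, take an ultraproduct of counterexamples $(G_k,I_k,K_k)$. The clique $K$ is $1$-dense, so it lies in a zone $X$. The set $X\setminus I$ is definable, contains $K$, and avoids $I$, a contradiction.
\end{proof}

\section{Separating far vertices}\label{sec:far}

Let $d\ge1$ and $U\subseteq V(G)$. A set is \emph{$d$-basic over $U$} if it is $d$-dense, or if it is the set of vertices near each of some $d$ pairwise far vertices of $U$.

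\begin{lemma}\label{lem:basic}
For $d>h$, every $d$-basic set is negligible.
\end{lemma}
\begin{proof}
By Theorem~\ref{thm:dense} it suffices to consider the vertices near each of $d$ pairwise far vertices $w_1,\dots,w_d$. Those adjacent to two of the $w_i$ lie in a zone. Each of the others has a common neighbor in $I$ with at least $h$ of the $w_i$, while being nonadjacent to them. If many of these vertices are pairwise far, then $h$ of them use the same $h$ vertices $w_i$. This contradicts~\eqref{eq:biclique}. So they form a dense set.
\end{proof}

\begin{lemma}\label{lem:transversal}
For all $d,m,r$ there is $c$ with the following property. Let $\Pp_1,\dots,\Pp_m$ be families of $r$-tuples from $U$. Then either there are pairwise far tuples $P_i\in\Pp_i$, or some union of at most $c$ sets that are $d$-basic over $U$ meets all tuples of some $\Pp_i$.
\end{lemma}
\begin{proof}
Call a family \emph{thick} if no finite union of basic sets meets all its tuples, and \emph{thin} otherwise. By saturation, it suffices to find the $P_i$ when all $\Pp_i$ are thick.

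Let $\Pp,\Pp'$ be thick and fix positions $i,j$. We claim that they have thick subfamilies such that, for each $P$ in the first, the members $P'$ of the second with $P'[j]$ near $P[i]$ form a thin family.

Suppose not. For every $k$, the tuples $P\in\Pp$ whose near family is met by $k$ basic sets then form a thin family. A thick family has $d$ members with pairwise far $i$th entries, since otherwise these entries form a basic set. By saturation, $\Pp$ has $d$ members with pairwise far $i$th entries and with thick near families in $\Pp'$. The vertices near all $d$ entries form a basic set. So for one entry $w$, the members of $\Pp$ with $i$th entry far from $w$ form a thick family. Replace $\Pp$ by this family, and $\Pp'$ by its members with $j$th entry near $w$. The supposition still holds, so we can repeat. After $d$ steps we have $d$ pairwise far vertices that are near every $j$th entry of a thick family, which is absurd.

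Apply the claim to all pairs $\Pp_p,\Pp_q$ with $p<q$ and all pairs of positions. Then choose $P_1,\dots,P_m$ greedily.
\end{proof}

We use Lemma~\ref{lem:transversal} for nonempty sets of bounded size by repeating entries. With Lemma~\ref{lem:basic}, it shows that finitely many families of such sets have a pairwise far transversal unless a zone meets all members of one family.

\begin{lemma}\label{lem:separate}
There are $m_0$ and $k_0$ such that, for any $m_0$ pairwise far vertices, there is a zone $X$ of level $k_0$ such that no component of $G-X$ meets the closed neighborhoods of all of them.
\end{lemma}
\begin{proof}
By saturation it suffices to find a zone of some level. Suppose that there is none for the \emph{terminals} $q_1,\dots,q_{m_0}$. Call a family of paths \emph{robust} if, for every zone, some member has its interior outside that zone. If a robust family is split into finitely many parts, one part is robust.

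For $i<j$, consider the induced $q_i$--$q_j$ paths whose inner vertices are not terminals and are adjacent to at most one terminal each. They form a robust family. A path is \emph{long} if it has more than $\ell$ inner vertices, and \emph{short} otherwise. Its \emph{head} consists of its first $\ell$ inner vertices, or of all of them if it is short.

Pass to a robust subfamily $\Pp_{ij}$ in which all paths are short or all are long, and all heads are adjacent to the same set of at most $\ell$ terminals. By Ramsey's theorem, we may keep a large set of terminals such that the heads in $\Pp_{ij}$ are adjacent to no kept terminal other than $q_i,q_j$, and all families are short or all are long. If they are short, Lemma~\ref{lem:transversal} gives an induced subdivided clique, contradicting~\eqref{eq:biclique}. So they are long.

Let $q$ be the first kept terminal and $q'$ the last. Let $\Pp$ be the family for $q,q'$, and put $n=2\ell+s+3$. By Lemma~\ref{lem:transversal}, choose pairwise far heads of paths to $q'$: take $n$ starting at $q$, and three starting at each of $n$ other terminals. The \emph{objects} are the $n$ heads at $q$, and the $n$ sets formed by another terminal and its three heads. They are pairwise anticomplete and anticomplete to $q'$. Each object of the second kind contains a spider and is anticomplete to $q$.

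We shrink $\Pp$ three times, keeping it robust. First, its interiors avoid the objects and the common neighbors of any two chosen heads. Each inner vertex then has neighbors in at most two objects. Second, all heads in $\Pp$ have neighbors in the same set of at most $2\ell$ objects, which we discard. Now truncate each interior at its first vertex with a neighbor in a remaining object, if there is one. Third, the last vertices of all truncated interiors have neighbors in the same set of at most two remaining objects. Let $Y$ be one of these, or $\{q'\}$ if there is none, and discard them as well.

By Lemma~\ref{lem:transversal}, there are two truncated interiors $P,P'$ with far heads. Suppose that $P$ has a vertex with a neighbor in the head of $P'$. Follow $P$ to the first such vertex, and return to $q$ along that head by a shortest path. Otherwise, follow $P'$ to its first vertex with a neighbor in the connected set $P\cup Y$, and return to $q$ by a shortest path through $P\cup Y$. In both cases we get a hole through $q$ that contains a whole head, and whose other vertices are anticomplete to all remaining objects. A remaining head at $q$ provides a tail, and $s$ remaining spiders complete an obstruction.
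\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

We return to the counterexample of Section~\ref{sec:alg} and distinguish two cases.

\emph{Case 1: some bad island $C$ has a decomposition, possibly not definable, in which no atom contains a bad island.} Replace $G$ by $G[C]$, keeping the same notion of definability, and put $\Gamma=G$.

\emph{Case 2: there is no such island.} Let $\Gamma$ be the graph on $V(G)$ in which distinct vertices are adjacent when they are near.

Write $B(Z)=N_\Gamma[Z]$. Call a set $Y$ \emph{closed} if $N(Y\cap I)\subseteq Y$. In Case 2 every set $B(Z)$ is closed.

A bad island $D$ \emph{escapes} a vertex $q$ if $D$ lies in a component of $G-X$ disjoint from $N[q]$, for some zone $X$ of level $k_1$. The constant $k_1$ is fixed in the next claim. That component is an island, so it is disjoint from $B(q)$. Bad islands inside $D$ also escape $q$. We take $k_1$ large enough that, by (B1) with the zone $N[q]$, every $q\in I$ can be escaped.

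\begin{claim}\label{cl:escape}
For $k_1$ large enough, the following holds for every bad island $D$. In Case 1, every vertex is escaped by some bad island inside $D$. In Case 2, this is true of at least one of any $m_0$ pairwise far vertices.
\end{claim}
\begin{proof}
Case 2 follows from Lemma~\ref{lem:separate} and (B1).

In Case 1, use the given decomposition, and let $A$ be a full atom containing the vertex $q$. No two cross edges at a node are anticomplete. By Lemmas~\ref{lem:basic} and~\ref{lem:transversal} and saturation, any node can be cut by a zone of bounded level. So a zone $X$ of bounded level isolates $A$. Take a bad island in $D-X$. Its component in $G-X$ is bad by (B3), so it lies in no atom. By Lemma~\ref{lem:cut}, it is disjoint from $N[q]$.
\end{proof}

\begin{claim}\label{cl:select}
For every $r$ there is $c$ with the following property. Let $D$ be a bad island and let $U\subseteq V(G)$. Suppose that every set $X$ is internally assigned a set $Q_X\subseteq U\setminus X$ of at most $r$ vertices. Then there are sets $X$, $Z'\subseteq U$, and $K'$, and a bad island $D'\subseteq D\setminus K'$, such that
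\begin{itemize}
\item $|Z'|\le c$ and $D'$ escapes every vertex of $Z'$;
\item $K'$ is $c$-dense, and is empty in Case 1;
\item $Q_X\subseteq Z'$ and $X\subseteq B(Z')\cup K'$.
\end{itemize}
\end{claim}
\begin{proof}
In Case 1, take $X=\emptyset$ and escape the vertices of $Q_X$ one by one.

In Case 2, put $d=\max(h+1,m_0)$, and let $c'$ be given by Lemma~\ref{lem:transversal} for $d,m_0,r$. Let $X$ range over the unions of at most $c'$ sets that are $d$-basic over $U$. If some $Q_X$ is empty, choose that $X$. Otherwise no such union meets all the sets $Q_X$, so some $m_0$ of them are pairwise far. Repeatedly apply Claim~\ref{cl:escape} to one unescaped vertex from each of them. After at most $rm_0$ steps some $Q_X$ is entirely escaped, and we choose that $X$.

Put $Q_X$ into $Z'$, and let $K'$ be the union of the $d$-dense sets making up $X$. Each other basic set in $X$ is defined by $d$ pairwise far vertices of $U$. Escape one of these vertices and add it to $Z'$. Finally, avoid $K'$ using Theorem~\ref{thm:dense} and (B1).
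\end{proof}

A \emph{configuration} $(Z,K,D)$ consists of a finite set $Z$ of \emph{terminals}, a dense set $K$ that is empty in Case 1, and a bad island $D$ that avoids $K$ and escapes every terminal. Its \emph{region} is the component of $G-(B(Z)\cup K)$ containing $D$. The next claim forgets terminals without enlarging the region.

\begin{claim}\label{cl:forget}
There is $c$ such that the following holds for all large $m$. Let $(Z,K,D)$ be a configuration with region $R$ and with $K$ $m_0$-dense. Let $T\subseteq Z$ be an independent set of $\Gamma$ of size $m$. Then there is a configuration $\bigl((Z\setminus T)\cup T_0\cup Z_1,\ K',\ D'\bigr)$ whose region lies in $R$, such that $K'$ is $c$-dense and
\[
T_0\subseteq T,\qquad |T_0|\le\tfrac34m+c,\qquad |Z_1|\le c,\qquad Z_1\cap B(Z\setminus T)=\emptyset.
\]
\end{claim}
\begin{proof}
Put $\eps=1/(4b+8)$, with $b$ from Lemma~\ref{lem:balanced}, and assume $m\ge1/\eps$. Put $U=V(G)\setminus(B(Z\setminus T)\cup K\cup T)$.

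Given a set $X$, consider the graph induced by $(U\setminus X)\cup T$. By Corollary~\ref{cor:net}, it has a bounded set $Q^1$ dominating its vertices with at least $\eps m$ neighbors in $T$. Delete $N[Q^1]\setminus T$. Every remaining vertex has fewer than $\eps m$ neighbors in $T$. Apply Lemma~\ref{lem:balanced} to what remains, obtaining a set $Q^2$, a graph $G'$, and a rigid decomposition of $G'$. Put $Q_X=(Q^1\cup Q^2)\setminus T$.

Apply Claim~\ref{cl:select} and fix the resulting $X$, together with its $Q^1$, $Q^2$, and $G'$. The new bad island avoids $X$ and escapes $Q^1\cup Q^2$ and $Z$, so it lies in $G'$. Some full atom $A$ contains a bad island inside it. In Case 2 this is the case assumption. In Case 1 we have $X=K=\emptyset$, so $G'$ and its decomposition are definable, and (B2) applies.

Next we isolate $A$ in $G'$ by at most four more applications of Claim~\ref{cl:select}. To cut a node, assign to a set $X'$ a cross edge at that node that avoids $X'\setminus T$, with its end in $T$ removed if it has one. If there is no such edge, assign the empty set. For the selected $X'$, either $X'$ meets all cross edges at the node, or both ends of a cross edge are escaped.

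Let $Z_1$ be the union of the sets $Z'$ from all these applications, and let $D'$ be the last bad island. Let $T_1$ consist of the vertices of $T$ in $Q^1$, in $Q^2$, and in the selected cross edges. Let $K'$ be the union of $K$ and all the dense sets obtained, together with the neighbors of the vertices of $I$ in this union. Then $K'$ is closed, and the island $D'$ avoids it. The sizes of $Z_1$ and $T_1$, and the density of $K'$, are bounded independently of $m$. Put
\[
Y=B\bigl((Z\setminus T)\cup T_1\cup Z_1\bigr)\cup K',
\]
and let $R^*$ be the component of $G-Y$ containing $D'$. The graph $G-Y$ lies in $G'$, and $Y$ isolates $A$. By Lemma~\ref{lem:cut}, $R^*$ lies in a full atom $A^*$.

A vertex of $T\cap N[R^*]$ lies in $N[Q^2]$, in $A^*$, or in $N_{G'}(A^*)$. The last set is dominated by two vertices of $G'$. Hence
\[
|T\cap N[R^*]|\le b\eps m+m/2+2\eps m=\tfrac34m.
\]
Put $T_0=T_1\cup(T\cap N[R^*])$. For $q\in T\setminus T_0$, the set $R^*$ avoids $B(q)$. This is clear in Case 1. In Case 2 it holds because $Y$ is closed, so that $R^*$ is an island disjoint from $N[q]$.

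The new region lies in $R^*$ and avoids $B(T_0)$. So it avoids $B(Z)\cup K$. It is connected and meets $D$, so it lies in $R$.
\end{proof}

Let $c$ be as in Claim~\ref{cl:forget}, and fix $m\ge12c+4$ large enough for that claim. By Ramsey's theorem, there is $k$ such that every graph with more than $k$ vertices and clique number at most $c+1$ has an independent set of size $m$. Call a configuration \emph{tidy} if $|Z|\le k$, the graph $\Gamma[Z]$ has clique number at most $c+1$, and $K$ is $m_0$-dense. A tidy configuration exists, with $Z=K=\emptyset$.

In a tidy configuration we may assume that $D$ has level at most a fixed constant $k_2$. Indeed, by Theorem~\ref{thm:dense} and saturation, $K$ lies in a zone of bounded level. By (B1) we may assume that $D$ avoids this zone. Delete it from $G$, together with the at most $k$ zones witnessing the escapes, and replace $D$ by the component containing it. This component is bad by (B3). It escapes all terminals and gives the same region.

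The tidy configurations with $D$ of level $k_2$ form a nonempty internal family. Choose one whose region $R$ is smallest. Since $I$ is a maximal independent set, the island $D$ contains a vertex $z\in I$. Escape $z$ and add it to $Z$. As $z\in R$, it has no neighbor in $Z$ in the graph $\Gamma$, and the new region is strictly smaller than $R$. If there are still at most $k$ terminals, we have a contradiction.

Otherwise there are $k+1$ terminals, and we apply Claim~\ref{cl:forget} to $m$ of them that are independent in $\Gamma$. Let $Z'$ be the new set of terminals. A clique of $\Gamma[Z']$ that meets $Z_1$ lies in $Z_1\cup T$, so the clique number remains at most $c+1$.

It remains to restore the density. Take a largest set of pairwise far vertices in $K'\setminus B(Z')$. It has at most $c$ elements. By Claim~\ref{cl:escape} we can escape all but fewer than $m_0$ of them. Add the escaped ones to $Z'$, obtaining $Z''$. They are isolated in $\Gamma[Z'']$. Replace $K'$ by $K'\setminus B(Z'')$. This set is far from the added vertices, so by maximality it is $m_0$-dense. The region has not grown, and
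\[
|Z''|\le k+1-m/4+3c\le k.
\]
We have found a tidy configuration whose region is smaller than $R$, a contradiction. So for some fixed parameter the algorithm of Section~\ref{sec:alg} is correct on all of $\Cc$. This proves Theorem~\ref{thm:main}.\qed

\end{document}
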